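\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\HC}{\mathcal{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\seq}{\subseteq}
\newcommand{\dist}{{\sf dist}}
\newcommand{\supp}{{\sf supp}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\defemph}[1]{\textbf{\emph{#1}}}

\begin{document}

\title{On Mappings of the Hypercube \\ that Avoid Worst-Case Faults}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $\eps>0$, let $N=2^n$, and let $F\seq\{0,1\}^n$ be an arbitrary set of at most $N^{1-\eps}$ faulty vertices of the hypercube. An \emph{embedding} of a graph into the faulty cube sends vertices to vertices outside $F$, and edges to paths that avoid $F$. We show that the following hold for all large $n$.
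\begin{itemize}
\item The $(n-1)$-dimensional cube has an injective embedding into the faulty cube whose dilation and congestion depend only on $\eps$.
\item The $n$-dimensional cube has such an embedding with load $2$. Hence the faulty cube emulates a fault-free cube of the same size with constant slowdown.
\end{itemize}
This settles a problem left open by Leighton, Maggs, and Sitaraman (SIAM J.\ Comput.\ 1998) and recorded by Bagchi et al.\ (SPAA 2004). The best previous bound known to us for such embeddings allows $(\log N)^{O(1)}$ faults. In one step of the proof, as in the work of Boczkowski and Shinkar, the stretch of a mapping is bounded through its distance from a reference mapping.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

This paper is about how much of the hypercube $\HC_n=\{0,1\}^n$ survives when an adversary deletes some of its vertices. Let $N=2^n$, and let $F\seq\HC_n$ be a set of \emph{faults}. An \defemph{embedding} of a graph $G$ into $\HC_n\setminus F$ is a mapping $\phi\colon V(G)\to\HC_n\setminus F$ together with, for each edge $\{x,x'\}$ of $G$, a path in $\HC_n\setminus F$ from $\phi(x)$ to $\phi(x')$. Its \defemph{load} is $\max_y|\phi^{-1}(y)|$, its \defemph{dilation} is the length of the longest path, and its \defemph{congestion} is the largest number of paths that use one edge of $\HC_n$.

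These notions come from parallel computation. In one step of a network every node computes, and every link carries a message. Faulty nodes can neither compute nor relay messages. An embedding with load $\ell$, dilation $d$ and congestion $c$ lets the faulty network emulate each step of $G$ in $O(\ell+d+c)$ steps~\cite{LMR94}.

H{\aa}stad, Leighton, and Newman~\cite{HLN87,HLN89} showed that the hypercube emulates itself with constant slowdown when its components fail \emph{at random} with constant probability. For \emph{worst-case} faults, Aiello and Leighton~\cite{AL91} obtained constant slowdown when $|F|\le(\log N)^{O(1)}$. Leighton, Maggs, and Sitaraman~\cite{LMS98} then showed that the butterfly and the shuffle-exchange network tolerate $N^{1-\eps}$ worst-case faults for every fixed $\eps>0$. Their emulations are not given by embeddings, and rely on redundant computation. For the hypercube they obtained only a partial result, for a restricted class of algorithms. Bagchi, Bhargava, Chaudhary, Eppstein, and Scheideler~\cite[Section 1.2]{BBCES04} record the general case as open, and expect a positive answer.

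\begin{problem}\label{prob:main}
Fix $\eps>0$. Can an $N$-vertex hypercube with $N^{1-\eps}$ worst-case faults emulate a fault-free $N$-vertex hypercube with constant slowdown?
\end{problem}

We are not aware of an earlier embedding of $\HC_n$ with constant load, dilation and congestion that tolerates more than polylogarithmically many worst-case faults.

\paragraph{Remark}
No such embedding tolerates $\omega(N/\sqrt n)$ faults. For any integer $g$, some residue class of Hamming weights modulo $g$ contains at most $N/g$ vertices. Deleting it leaves components with at most $gN/\sqrt n$ vertices, so every embedding of $\HC_n$ has load at least $\sqrt n/g$.

\medskip
A related line of work studies the stretch of mappings from a cube into a given subset of a cube. Benjamini, Cohen, and Shinkar~\cite{BCS16} found a bi-Lipschitz bijection onto the Hamming ball of density $1/2$, and random sets were treated in~\cite{RS18,JS21}. For arbitrary dense sets, Boczkowski and Shinkar~\cite{BS23} bounded the \emph{average} stretch by $O(\sqrt n)$, and Karamanlis and Kravaris~\cite{KK26} found almost undistorted copies of cubes of dimension about $n^{1/3}$. Our target set is much denser than in these works, but we need a cube of almost full dimension, constant stretch on every edge, and constant congestion.

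\subsection{An embedding that avoids $N^{1-\eps}$ faults}

Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$ there are $C=O(\eps^{-7})$ and $n_0$ such that the following holds. If $n\ge n_0$ and $F\seq\HC_n$ has size at most $2^{(1-\eps)n}$, then $\HC_{n-1}$ has an embedding into $\HC_n\setminus F$ with load $1$, and with dilation and congestion at most $C$.
\end{theorem}

We have not optimized the dependence on $\eps$. Faulty edges are covered too, by declaring one endpoint of each to be faulty. The theorem answers Problem~\ref{prob:main} positively, by a fixed embedding and with no redundant computation.

\begin{corollary}\label{cor:main}
Under the same assumptions, $\HC_n$ has an embedding into $\HC_n\setminus F$ with load $2$, dilation at most $C$ and congestion at most $2C$. In particular, the faulty cube emulates $\HC_n$ with slowdown $O(C)$.
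\end{corollary}
\begin{proof}
Delete the last coordinate and apply Theorem~\ref{thm:main}. Edges in the last direction get paths of length $0$, and every other path is used twice.
\end{proof}

\subsection{From transport plans to embeddings}

Boczkowski and Shinkar~\cite{BS23} construct their bijections indirectly. They first find a fractional object, namely a transport plan or a two-to-one mapping. They round it to a bijection using the Birkhoff--von Neumann theorem or a perfect matching, and they bound the stretch by the triangle inequality. The last step is the observation that for any two mappings $\phi$ and $\psi$,
\begin{equation}\label{eq:triangle}
\dist(\phi(x),\phi(x'))\le\dist(\psi(x),\psi(x'))+\dist(\phi(x),\psi(x))+\dist(\phi(x'),\psi(x')).
\end{equation}
We use this inequality with worst-case distances in place of averages. The reference mapping $\psi$ cannot be the identity, since $F$ may contain a ball of linear radius. We build it from two ingredients.

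The first is a sparse random invertible matrix $M$ over $\F_2$. The mapping $x\mapsto Mx$ is Lipschitz, but its inverse is very far from Lipschitz. We show that $M^{-1}$ scatters any fixed set of size $N^{1-\Omega(\eps)}$ into \emph{islands} of small diameter, at linear distance from each other. The second is a random repetition code $\Gamma$. On each island we add to $Mx$ a codeword that moves the whole island off the faults, and we switch the codeword on gradually near the boundary of the island. If all islands used the same codeword, the result would be a bijection. Choosing the codewords at random therefore gives an almost doubly stochastic transport plan that avoids $F$. We round it in three stages: on the islands, inside cells of bounded diameter, and on the paths.

Several other ideas are borrowed. Sparse matrices serve as Lipschitz bijections in~\cite{RS18}. The scattering lemma adapts Gallager's analysis of sparse codes~\cite{Gal62} and the list-decoding argument of Zyablov and Pinsker~\cite{ZP81}. Hamming codes are used for faulty cubes in~\cite{AL91}, and mappings are balanced inside blocks of bounded diameter in~\cite{JS21}. Random detours go back to Valiant~\cite{Val82}, and the rounding of paths is that of Beck and Fiala~\cite{BF81} and Karp et al.~\cite{KLRTVV87}.

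\subsection{Roadmap and notation}

Section~\ref{sec:rounding} deduces Theorem~\ref{thm:main} from the existence of a suitable mapping $\psi$. Section~\ref{sec:plan} constructs $\psi$ from two lemmas on random linear maps, which are proved in Section~\ref{sec:random}.

We identify $\HC_n$ with $\F_2^n$, and write $|x|$ for the Hamming weight, $e_i$ for the unit vectors and $\one_B$ for the indicator vector of $B\seq[n]$. The \emph{$t$-neighborhood} of a set consists of the points at distance at most $t$ from it. For $t\le1/2$, a ball of radius $tn$ has at most $2^{h(t)n}$ points, where the binary entropy satisfies $h(t)\le2\sqrt t$. Throughout we assume, without loss of generality, that $\eps\le1/10$ and $F\ne\emptyset$, and we take $n$ sufficiently large in terms of $\eps$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:rounding}

Let $q$ be the power of $2$ with $n/16<q\le n/8$. A \defemph{frame} consists of four disjoint sets $K_1,\dots,K_4\seq[n]$ of size $q-1$. Given a frame, define
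\[
U_t=\{0\}\cup\{e_k:k\in K_t\},\qquad U=U_1+U_2+U_3+U_4,\qquad U^{(t)}=\sum_{s\ne t}U_s .
\]
Thus $|U|=q^4$ and $|U^{(t)}|=q^3$. Fix a Hamming code on each $K_t$, and call $c\in\HC_n$ a \emph{center} if its restriction to every $K_t$ is a codeword. Hamming codes are perfect, so each $y\in\HC_n$ has a unique representation
\[
y=c(y)+u_1(y)+u_2(y)+u_3(y)+u_4(y)
\]
with $c(y)$ a center and $u_t(y)\in U_t$. The sets $c+U$, for centers $c$, are called \defemph{cells}. They partition $\HC_n$ and have diameter at most $8$.

The main part of the proof is the next lemma.

\begin{lemma}\label{lem:main}
There is $D=O(\eps^{-7})$ such that for every $F$ of size at most $2^{(1-\eps)n}$ there exist a frame, a subcube $G=\{x:x_{i_0}=0\}$, a mapping $\psi\colon\HC_n\to\HC_n$, and a walk $W(x,x')$ from $\psi(x)$ to $\psi(x')$ for each ordered pair of adjacent vertices, with the following properties.
\begin{enumerate}
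\item $\dist(\psi(x),F)>\sqrt n$ for all $x$.
\item Every walk $W(x,x')$ has length at most $D$.
\item Every cell contains $\psi(x)$ for at most $q^4$ points $x\in G$.
\item Every translate of every $U^{(t)}$ contains $\psi(x)$ for at most $2q^3$ points $x\in\HC_n$.
\item For all $z\in\HC_n$ and $j\in[n]$, the walks together make at most $Dq^4$ steps in direction $j$ that start in $z+U$.
\end{enumerate}
\end{lemma}

Its proof is deferred to Section~\ref{sec:plan}. To deduce the theorem we also need a standard rounding lemma~\cite{BF81,KLRTVV87}, whose proof we include.

\begin{lemma}\label{lem:round}
Suppose that each of finitely many requests has a probability distribution on walks of length at most $\ell$ in $\HC_n$, and that every edge of $\HC_n$ is traversed at most $\kappa$ times in expectation, summed over the requests. Then one can choose a walk from the support of each distribution so that every edge is traversed at most $\kappa+2\ell$ times.
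\end{lemma}
\begin{proof}
Regard the probabilities as weights, one for each request and walk. Call a walk \emph{floating} if its weight is in $(0,1)$, and suppose there are $f>0$ floating walks. At most $f/2$ requests have a floating walk, since such a request has at least two. Call an edge \emph{heavy} if the floating walks, counted without weights, traverse it more than $2\ell$ times. There are fewer than $f/2$ heavy edges.

Keeping fixed the total weight of each request and the weighted traffic on each heavy edge thus imposes fewer than $f$ linear conditions on the floating weights. Move these weights along a line on which the conditions hold, until one of them reaches $0$ or $1$, and repeat. The traffic on an edge is unchanged while it is heavy, and grows by at most $2\ell$ afterwards.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:main}. We embed $G$, which is a copy of $\HC_{n-1}$.

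Consider the transport plan that spreads a unit mass from each $x\in G$ uniformly over the cell of $\psi(x)$. By item~3 every vertex receives mass at most $1$. Hence the support of the plan contains an injection $\phi\colon G\to\HC_n$. It can be chosen separately in each cell. So $\phi(x)$ and $\psi(x)$ lie in the same cell, and by~\eqref{eq:triangle} the stretch of $\phi$ on every edge is at most $D+16$. It remains to choose the paths.

Let $P(y)$ be the walk from $y$ to $c(y)$ that removes $u_1(y),\dots,u_4(y)$ in this order. For an edge $\{x,x'\}$ of $G$, choose $u=u_1+\dots+u_4\in U$ uniformly, and concatenate the following walks.
\begin{enumerate}
\item[(a)] Go from $\phi(x)$ to $\phi(x)+u$ by adding $u_1,\dots,u_4$ in this order.
\item[(b)] Follow the translated walk $P(\phi(x))+u$, and then the reverse of $P(\psi(x))+u$. This leads to $\psi(x)+u$.
\item[(c)] Follow $W(x,x')+u$ to $\psi(x')+u$.
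\item[(d)] Follow the walks (a) and (b) of $x'$ in reverse, to $\phi(x')$.
\end{enumerate}
The result has length at most $D+24$. It stays within distance $D+32<\sqrt n$ of $\psi(x)$, so it avoids $F$ by item~1.

Fix $z$ and $j$. We bound the expected number of steps from $z$ to $z+e_j$, over all edges of $G$, reading every reversed walk in its original direction. By item~5, the walks (c) contribute at most $D$. The other walks contribute only if $j\in K_t$ for some $t$, and each $x\in G$ takes part in at most $n$ edges.

For the walks (a), condition on $u_1,\dots,u_{t-1}$. At most one $x$ satisfies $\phi(x)+u_1+\dots+u_{t-1}=z$, and $u_t=e_j$ with probability $1/q$. So these walks contribute at most $n/q\le16$.

For the walks (b), the probability that $P(y)+u$ makes the given step is $q^{-4}$ if $y$ belongs to
\[
T=\{y:\ u_t(y)=e_j\ \text{ and }\ y+u_1(y)+\dots+u_{t-1}(y)\in z+U\},
\]
and is $0$ otherwise. The set $T$ is a translate of $U^{(t)}$. Indeed, membership of $y$ in $T$ means the following.
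\begin{itemize}
\item Outside the frame, $y$ agrees with $z$.
\item On $K_s$ with $s<t$, it is within distance $1$ of the codeword nearest to $z$.
\item On $K_t$, it equals $e_j$ plus the codeword nearest to $z+e_j$.
\item On $K_s$ with $s>t$, it is within distance $1$ of $z$.
\end{itemize}
By the injectivity of $\phi$ and item~4, these walks contribute at most $n(q^3+2q^3)/q^4\le48$.

Therefore every edge of $\HC_n$ is traversed at most $2(D+64)$ times in expectation. Apply Lemma~\ref{lem:round}, and shorten the chosen walks to paths. The resulting embedding has load $1$, dilation at most $D+24$, and congestion at most $4D+176$.
\end{proof}

\section{A transport plan that avoids the faults}\label{sec:plan}

Here we prove Lemma~\ref{lem:main}. Set
\[
\rho=(\eps/8)^2,\qquad \eta=\rho/16,\qquad b=\lceil4/\eps\rceil,\qquad m=\lfloor n/b\rfloor,
\]
so that $h(\rho)\le\eps/4$. Call a set $E\seq\HC_n$ \defemph{small} if $|E|\le2^{(1-\eps/2)n}$. We use two lemmas, in which the $o(1)$ terms are uniform over $E$.

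\begin{lemma}\label{lem:matrix}
There are integers $\Delta=O(\eps^{-7})$ and $\lambda=O(\eps^{-4})$, and a random invertible $n\times n$ matrix $M$ over $\F_2$ with at most $\Delta$ ones in each row and column, such that the following hold for $w=\lceil n/\lambda\rceil$.
\begin{enumerate}
\item For every fixed small set $E$, with probability $1-o(1)$ every connected component of the $w$-neighborhood of $M^{-1}E$ has Hamming diameter at most $\rho n$.
\item With probability $1-o(1)$ there is a set $K\seq[n]$ of size at least $n/2$ such that $|M^{-1}u|>\rho n$ for every nonzero $u$ of weight at most $8$ supported on $K$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:code}
Let $B_1,\dots,B_m$ be a uniformly random sequence of disjoint $b$-element subsets of $[n]$. For $a\in\F_2^m$ let $v(a)=\sum_sa_s\one_{B_s}$, and let $\Gamma=\{v(a):a\in\F_2^m\}$. For every fixed small set $E$, with probability $1-o(1)$ every coset of $\Gamma$ has at most $\eta2^m$ points in $E$.
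\end{lemma}

\subsection{The construction}

Let $F^+$ be the $\sqrt n$-neighborhood of $F$. Then $|F^+|\le|F|(n+1)^{\sqrt n}\le2^{(1-3\eps/4)n}$, and so both of the sets
\[
E_1=F^++\Gamma,\qquad E_2=F^++\{Mz:|z|\le\rho n\}
\]
are small. Choose $M$ and $B_1,\dots,B_m$ independently. Then $E_1$ is independent of $M$, and $E_2$ is independent of the blocks. Hence we can fix an outcome in which Lemma~\ref{lem:matrix} holds for $E_1$ and Lemma~\ref{lem:code} holds for $E_2$. We also fix a frame inside $K$.

Let $S=M^{-1}E_1$. The connected components of the $w$-neighborhood of $S$ are called \defemph{islands}. Define
\[
r(x)=\max\{0,\ m-\lambda\cdot\dist(x,S)\}.
\]
The function $r$ equals $m$ on $S$, vanishes when $\dist(x,S)\ge w$, and changes by at most $\lambda$ along an edge. Since $S$ is a union of cosets of $M^{-1}\Gamma$,
\begin{equation}\label{eq:invariant}
r\text{ is constant on every coset of }M^{-1}\Gamma .
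\end{equation}

\paragraph{A family of bijections.}
For $\omega=(a,\tau)\in\F_2^m\times\Z_m$ and an integer $0\le k\le m$, define
\[
\gamma_\omega(k)=\sum_{s=1}^ka_{\tau+s}\one_{B_{\tau+s}},\qquad \psi_\omega(x)=Mx+\gamma_\omega(r(x)),
\]
where indices are taken modulo $m$. Note that $\gamma_\omega(k)\in\Gamma$, $\gamma_\omega(0)=0$ and $\gamma_\omega(m)=v(a)$. By~\eqref{eq:invariant}, $\psi_\omega$ is a bijection of $\HC_n$, with
\begin{equation}\label{eq:inverse}
\psi_\omega^{-1}(y)=M^{-1}\bigl(y+\gamma_\omega(r(M^{-1}y))\bigr).
\end{equation}

For $x'=x+e_i$ we define a walk $W_\omega(x,x')$ from $\psi_\omega(x)$ to $\psi_\omega(x')$ in two phases. The first phase flips the coordinates of $\supp(Me_i)$ in increasing order, and reaches $Mx'+\gamma_\omega(r(x))$. The second phase moves the argument of $\gamma_\omega$ from $r(x)$ to $r(x')$, one unit at a time. Each unit flips at most one block, and does so in increasing order of coordinates. The walk has length at most $\Delta+b\lambda$, and each phase makes at most one step in any direction.

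\paragraph{Choosing a bijection on each island.}
Say that $\omega=(a,\tau)$ is \emph{admissible} for an island $I$ if $Mx+v(a)\notin F^+$ for all $x\in I$. Fix $x_0\in I$. The diameter of $I$ is at most $\rho n$, so an inadmissible $\omega$ satisfies $Mx_0+v(a)\in E_2$. Therefore
\begin{equation}\label{eq:admissible}
\text{at least a $(1-\eta)$-fraction of all $\omega$ are admissible for $I$.}
\end{equation}
Independently for each island $I$, choose a uniformly random admissible $\omega_I$. Set $\psi=\psi_{\omega_I}$ on $I$, and $\psi(x)=Mx$ outside the islands. For an edge inside $I$ set $W=W_{\omega_I}$. Every other edge has an endpoint outside all islands, so $r$ vanishes at both of its endpoints. For such an edge $W_\omega$ does not depend on $\omega$, and we set $W=W_\omega$.

The joint law of a uniform $x$ and $\psi(x)$ is the transport plan described in the introduction. We show that one sample of $\psi$ satisfies Lemma~\ref{lem:main} with high probability.

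\subsection{Proof of Lemma~\ref{lem:main}}

Let $D=4(\Delta+2b\lambda)$. Item~2 is clear. For item~1, suppose first that $x\in S$. Then $r(x)=m$, and $\psi(x)\notin F^+$ by admissibility. If $x\notin S$, then the coset $Mx+\Gamma$ is disjoint from $F^+$, and it contains $\psi(x)$.

Each inequality in items 3--5 bounds a count $X$ of vertices or of steps. We can write $X=X_0+\sum_IX_I$, where $X_0\ge0$ is deterministic and $X_I\ge0$ depends only on $\omega_I$. Let $X(\omega)$ be the same count for $\psi_\omega$ and $W_\omega$, with a single uniformly random $\omega$. By~\eqref{eq:admissible},
\begin{equation}\label{eq:compare}
\E[X]\le\E_\omega[X(\omega)]/(1-\eta).
\end{equation}
The following three claims control the summands and the expectations.

\begin{claim}\label{claim:island}
In items 3 and 4 we have $X_I\le n$, and in item 5 we have $X_I\le6\lambda n^2$.
\end{claim}

\begin{claim}\label{claim:cell}
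For a suitable $i_0$, every count in item 3 satisfies $\E_\omega[X(\omega)]\le(1-\rho/8)q^4$.
\end{claim}

\begin{claim}\label{claim:steps}
Every count in item 5 satisfies $\E_\omega[X(\omega)]\le(\Delta+2b\lambda)q^4$.
\end{claim}

In item 4 we have $X(\omega)=q^3$, as $\psi_\omega$ is a bijection. So by~\eqref{eq:compare}, $\E[X]$ is at most
\[
\mu=(1-\rho/16)q^4,\qquad \mu=\tfrac43q^3,\qquad \mu=\tfrac12Dq^4
\]
in items 3, 4 and 5, respectively. In each case the required bound is at least $(1+\eta)\mu$. If all the $X_I$ lie in $[0,\Lambda]$, the Chernoff bound gives
\[
\Pr[X>(1+\eta)\mu]\le\exp\bigl(-\eta^2\mu/(3\Lambda)\bigr).
\]
By Claim~\ref{claim:island} we may take $\Lambda$ with $\mu/\Lambda=\Omega_\eps(n^2)$. There are at most $(n+5)2^n$ inequalities, so all of them hold with probability $1-o(1)$. This proves Lemma~\ref{lem:main}, assuming the claims. \qed

\begin{proof}[Proof of Claim~\ref{claim:island}]
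For every $y$, at most one $x\in I$ satisfies $Mx\in y+U$. Indeed, for two such points $x\ne x'$ the vector $M(x+x')$ is nonzero, is supported on $K$, and has weight at most $8$. Hence $|x+x'|>\rho n$, which exceeds the diameter of $I$.

Fix $\omega_I$. The offset $\psi(x)+Mx$ takes at most $m+1\le n$ values on $I$, and each set in items 3 and 4 lies in a translate of $U$. This gives the first bound.

In item 5, a step of $W(x,x+e_i)$ in direction $j$ starts at $Mx$ plus an offset that is determined by $i$, $r(x)$, $r(x+e_i)$ and the phase. These data can be chosen in at most $n\cdot(m+1)\cdot(2\lambda+1)\cdot2\le6\lambda n^2$ ways. For each choice, at most one $x\in I$ gives a step that starts in $z+U$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:cell}]
Let $u,u'$ be independent and uniform in $U_1$. By the choice of $K$,
\[
\E\,|M^{-1}(u+u')|\ge(1-1/q)\rho n\ge\rho n/2 .
\]
So for some $i_0$ the linear functional $\theta(y)=(M^{-1}y)_{i_0}$ satisfies $\Pr[\theta(u)\ne\theta(u')]\ge\rho/2$. It follows that $\theta$ takes each of its two values on at least a $\rho/4$-fraction of $U_1$. A cell is a disjoint union of translates of $U_1$, so $\theta=1$ on at least a $\rho/4$-fraction of every cell.

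Let $\theta(y)=1$ and $k=r(M^{-1}y)$. By~\eqref{eq:inverse}, $\psi_\omega^{-1}(y)\in G$ if and only if $\theta(\gamma_\omega(k))=1$. For fixed $\tau$ the value $\theta(\gamma_\omega(k))$ is a linear function of $a$, so it equals $1$ with probability at most $1/2$. Every other point of the cell has only one preimage under $\psi_\omega$. Summing over the cell proves the claim.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:steps}]
It suffices to show that for all $y$ and $j$, the walks $W_\omega(x,x+e_i)$ together make at most $\Delta+2b\lambda$ steps from $y$ in direction $j$, in expectation over $\omega$.

A step of the first phase requires $M_{ji}=1$, which leaves at most $\Delta$ values of $i$. Given $i$, the point $y$ determines $\psi_\omega(x)$, and hence $x$. So there are at most $\Delta$ such steps.

A step of the second phase requires $j$ to lie in a block $B$. Fix $i$, and let $B'=\{k\in B:k<j\}$. If $W_\omega(x,x+e_i)$ makes the step, then
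\[
y\in Mx+Me_i+\one_{B'}+\Gamma .
\]
Thus the coset $x+M^{-1}\Gamma$ is determined by $y$, $j$ and $i$. By~\eqref{eq:invariant}, so are $r(x)$ and $r(x+e_i)$, independently of $\omega$. Given $\omega$, these values determine the offset $y+Mx$, so at most one $x$ makes the step. Moreover, the step can occur only if $B=B_{\tau+s}$ for some $s$ with
\[
\min\{r(x),r(x+e_i)\}<s\le\max\{r(x),r(x+e_i)\}.
\]
There are at most $\lambda$ such $s$, so this has probability at most $\lambda/m$ over $\tau$. Summing over $i$ gives $n\lambda/m\le2b\lambda$.
\end{proof}

\section{Random linear maps and small sets}\label{sec:random}

It remains to prove Lemmas~\ref{lem:matrix} and~\ref{lem:code}. In both proofs we let $L=\lceil8/\eps\rceil$.

\subsection{Proof of Lemma~\ref{lem:matrix}}

Set
\[
\beta=(\eps/32)^2,\qquad\lambda=\lceil128/\beta^2\rceil,\qquad d=\lceil\lambda\ln(16/\beta)\rceil,\qquad\Delta=\lceil4d/\beta\rceil+1 .
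\]
Then $w\le(\beta/8)^2n$, and consequently
\begin{equation}\label{eq:parameters}
h(\beta)\le\eps/16,\qquad h(w/n)\le\beta/4,\qquad 8Lw\le\beta n\le\rho n .
\end{equation}
Let $M_0$ be the random matrix whose columns are independent, each being the sum of $d$ independent uniformly random unit vectors. Put $p=2^{-(1-\beta/4)n}$.

\begin{claim}\label{claim:fresh}
Let $J\seq[n]$, and suppose that $|\supp(z)\setminus J|\ge w$. Conditioned on the columns of $M_0$ indexed by $J$, the vector $M_0z$ takes each value with probability at most $p$.
\end{claim}
\begin{proof}
After conditioning, $M_0z$ is a constant plus a sum of $k\ge dw$ independent uniform unit vectors. By Fourier inversion, each value has probability at most
\[
2^{-n}\sum_{\xi\in\HC_n}\Bigl|1-\frac{2|\xi|}{n}\Bigr|^k\le2^{1-n}\sum_{\xi\in\HC_n}e^{-2k|\xi|/n}=2^{1-n}\bigl(1+e^{-2k/n}\bigr)^n .
\]
Since $k/n\ge d/\lambda$, this is at most $2^{1-n}(1+\beta/16)^n\le p$.
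\end{proof}

\paragraph{Defining $M$.}
Replace by zero every row of $M_0$ that has more than $4d/\beta$ ones, and call the result $M_1$. At most $\beta n/4$ rows are affected. Choose a largest invertible square submatrix of $M_1$, and add a permutation matrix to the submatrix formed by the remaining rows and columns. Call the result $M$. The Schur complement of the chosen submatrix was zero and is now a permutation matrix, so $M$ is invertible. Its rows and columns have at most $\Delta$ ones.

By Claim~\ref{claim:fresh} and~\eqref{eq:parameters},
\[
\E\,|\ker M_0|\le2^{h(w/n)n}+2^np\le2\cdot2^{\beta n/4}.
\]
So with probability $1-o(1)$ the corank of $M_0$ is at most $\beta n/2$, and that of $M_1$ is at most $3\beta n/4$. Then $M$ and $M_0$ differ in at most $\beta n$ rows, which gives
\begin{equation}\label{eq:close}
\dist(Mx,M_0x)\le\beta n\qquad\text{for all }x .
\end{equation}

\paragraph{Proof of item 1.}
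Let $E'$ be the $\beta n$-neighborhood of $E$, so that $|E'|\le2^{(1-7\eps/16)n}$. Call a tuple $(y,z_1,\dots,z_L)$ of vectors \emph{bad} if the following hold for every $t$.
\begin{itemize}
\item $|z_t|\le4Lw$.
\item At least $w$ elements of $\supp(z_t)$ lie outside the supports of $z_1,\dots,z_{t-1}$.
\item $y+M_0z_t\in E'$.
\end{itemize}
By~\eqref{eq:parameters}, at most $2^n2^{L\eps n/16}$ tuples satisfy the first two conditions. Applying Claim~\ref{claim:fresh} for $t=1,\dots,L$ in turn, we see that each of them is bad with probability at most $(|E'|p)^L$. As $\beta/4\le\eps/16$, a bad tuple exists with probability at most
\[
2^n\bigl(2^{\eps n/16}\,|E'|\,p\bigr)^L\le2^{n-L\eps n/4}\le2^{-n}.
\]

Assume that there is no bad tuple and that~\eqref{eq:close} holds. Let $S=M^{-1}E$, and note that $M_0S\seq E'$. Let $I$ be a component of the $w$-neighborhood of $S$, and fix $x_0\in S\cap I$. Every point of $S\cap I$ can be reached from $x_0$ by a sequence of points of $S\cap I$ with consecutive distances at most $2w+1\le3w$. To see this, take a path in $I$ and replace each of its vertices by a nearest point of $S$.

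Start with $J_0=\emptyset$. Given $J_{t-1}$, let $f_t(x)=|\supp(x+x_0)\setminus J_{t-1}|$, and stop if $f_t<w$ on all of $S\cap I$. Otherwise, follow a sequence as above from $x_0$ to a point with $f_t\ge w$, and let $x_t$ be its first point with $f_t\ge w$. Since $f_t(x_0)=0$, we have $w\le f_t(x_t)<4w$. Put
\[
z_t=x_t+x_0,\qquad J_t=J_{t-1}\cup\supp(z_t),
\]
so that $|z_t|\le|J_t|\le4tw$.

If this process produced $z_1,\dots,z_L$, then $(M_0x_0,z_1,\dots,z_L)$ would be bad. Hence it stops at some $t\le L$. Then $S\cap I$ lies within distance $4(L-1)w+w$ of $x_0$, and $I$ lies within distance $4Lw$ of $x_0$. The diameter of $I$ is therefore at most $8Lw\le\rho n$.

\paragraph{Proof of item 2.}
By Claim~\ref{claim:fresh}, the probability that some $z$ with $w\le|z|\le2\rho n$ has $|M_0z|\le n/4$ is at most $2^{(h(2\rho)+h(1/4))n}p$. This is $o(1)$, since $h(2\rho)<0.04$ and $h(1/4)<0.82$. Together with~\eqref{eq:close}, it shows that with probability $1-o(1)$ every $z$ satisfies
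\begin{equation}\label{eq:gap}
|z|\le2\rho n\ \text{ and }\ |Mz|\le n/5\quad\Longrightarrow\quad|z|<w .
\end{equation}

Call a nonzero vector $u$ \emph{short} if $|u|\le8$ and $|M^{-1}u|\le\rho n$. We show that~\eqref{eq:gap} rules out $w$ short vectors with disjoint supports. Suppose that $u^1,\dots,u^w$ are such vectors, and let $V$ be the span of $M^{-1}u^1,\dots,M^{-1}u^w$. Every $z\in V$ has $|Mz|\le8w\le n/5$. Adding a generator to a vector of weight less than $w$ gives weight at most $w+\rho n\le2\rho n$. So by~\eqref{eq:gap} and induction on the number of generators, every vector in $V$ has weight less than $w$. But $V$ has dimension $w$, so it projects onto some $w$ coordinates, and hence contains a vector of weight at least $w$. This is a contradiction.

Take a maximal family of short vectors with disjoint supports, and let $K$ be the complement of the union of their supports. Then $|K|\ge n-8w\ge n/2$, and no short vector is supported on $K$. \qed

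\subsection{Proof of Lemma~\ref{lem:code}}

Choose $a^1,\dots,a^L\in\F_2^m$ uniformly, independently of each other and of the blocks. Let $\mathcal A$ be the event that the empirical distribution of the $m$ vectors $(a^1_s,\dots,a^L_s)\in\F_2^L$ has entropy at least $L-1$. By the law of large numbers, $\Pr[\mathcal A]=1-o(1)$. Let $\mathcal B$ be the event that some $y$ satisfies $y+v(a^t)\in E$ for all $t\in[L]$.

Fix $a^1,\dots,a^L$ for which $\mathcal A$ holds. Over the choice of the blocks, the $n\times L$ matrix with columns $v(a^1),\dots,v(a^L)$ is uniform on its orbit under row permutations. By the standard lower bound on multinomial coefficients, this orbit has size at least
\[
(n+1)^{-2^L}\,2^{bm(L-1)}\ge2^{(L-2)n}.
\]
At most $2^n|E|^L$ matrices satisfy $\mathcal B$. Hence
\[
\Pr[\mathcal A\cap\mathcal B]\le2^{(3-\eps L/2)n}\le2^{-n}.
\]

Now fix blocks for which some coset of $\Gamma$ has more than $\eta2^m$ points in $E$. Over the choice of $a^1,\dots,a^L$, the event $\mathcal A\cap\mathcal B$ has probability at least $\eta^L-o(1)\ge\eta^L/2$. Such blocks therefore occur with probability at most $2\eta^{-L}2^{-n}$. \qed

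\section{Concluding remarks and open problems}

\paragraph{More faults.}
Theorem~\ref{thm:main} allows $N^{1-\eps}$ faults for every fixed $\eps$, while the remark in the introduction excludes $\omega(N/\sqrt{\log N})$ faults. We do not know where the threshold lies. In particular, we have not shown that $C$ must grow as $\eps$ decreases.

\begin{problem}
Is there an absolute constant $C$ such that, for every $\eps>0$ and all large $n$, any $N^{1-\eps}$ faults admit an embedding of $\HC_n$ with load, dilation and congestion at most $C$?
\end{problem}

\paragraph{Bi-Lipschitz embeddings.}
Our mapping may bring distant points close together. The proof depends on this, because the islands arise from the failure of $M^{-1}$ to be Lipschitz.

\begin{problem}
If $|F|\le N^{1-\eps}$, is there a bi-Lipschitz injection from $\HC_{n-1}$ into $\HC_n\setminus F$ with constants that depend only on $\eps$?
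\end{problem}

\paragraph{Local reconfiguration.}
The construction uses full knowledge of $F$. It would be interesting to know whether the surviving processors can find a comparable embedding by themselves in $(\log N)^{O(1)}$ steps.

\end{document}
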